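\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\DeclareMathOperator{\divg}{div}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\cM}{\mathcal M}
\newcommand{\sP}{\mathsf P}
\newcommand{\be}{\mathbf e}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\title{Unique ergodicity of the multi-dimensional compressible Navier--Stokes--Korteweg system with degenerate random forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the compressible Navier--Stokes--Korteweg system with quantum capillarity, in a box of dimension $N\le3$ with slip walls, has exactly one invariant measure when white noise acts on its $N2^{N-1}$ lowest Fourier modes. The viscosity and capillarity constants are equal, and the adiabatic exponent is any $\gamma\ge1$, with $\gamma<3$ if $N=3$. Neither the noise nor the data need be small. Every solution is global, and its law converges to the invariant measure at a stretched exponential rate, uniformly over all initial data. The proof combines a logarithmic estimate of Huang, Meng and Zhang for the effective velocity with a damping produced by the walls. Together they bound $\log\rho$, $u$ and all their derivatives at positive times by a power of the size of the noise, whatever the initial state. As far as we know, this is the first unique ergodicity theorem for a compressible viscous fluid in two or three dimensions without a smallness assumption.
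\end{abstract}

\section{Introduction}

Korteweg's theory, in the form given by Dunn and Serrin \cite{DS}, describes capillarity by a stress that depends on derivatives of the density. A viscosity proportional to the density and a capillarity inversely proportional to it give the quantum Navier--Stokes equations \cite{Ju}. Under a random body force they read
\begin{equation}\label{NSK}
\begin{cases}
d\rho+\divg(\rho u)\,dt=0,\\
d(\rho u)+\big[\divg(\rho u\otimes u)+\nabla P-2\nu\divg(\rho\mathbb Du)\big]dt
=\kappa^2\divg(\rho\nabla^2\log\rho)\,dt+\rho\,d\eta .
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ the velocity, $\mathbb Du$ the symmetric part of $\nabla u$, and $P=A\rho^\gamma$ the pressure, with $A>0$. The noise is
\[
\eta(x,t)=\sum_{k=1}^d f_k(x)\,\omega_k(t),
\]
where the $f_k$ are smooth vector fields and $\omega$ is a standard Brownian motion in $\mathbb R^d$. We assume throughout that
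\begin{equation}\label{coef}
\nu=\kappa>0 .
\end{equation}
Rescaling $t$, $u$ and $\rho$ changes only $A$ and the amplitudes of the $f_k$, and these are arbitrary. We may therefore take $\nu$, $\kappa$ and the mean density equal to $1$.

The statistical theory of turbulence presumes that a randomly stirred fluid has a unique statistically steady state. For the two-dimensional incompressible Navier--Stokes equations, Flandoli and Maslowski \cite{FM} proved this when all modes are forced. Hairer and Mattingly \cite{HM06} showed that four forced modes suffice at every viscosity, and they extended their method to a class of semilinear equations in \cite{HM11}. Kuksin, Nersesyan and Shirikyan \cite{KNS} obtained exponential mixing for bounded degenerate noises by a control argument.

Much less is known for compressible fluids. For the Navier--Stokes system in three dimensions, Breit and Hofmanov\'a \cite{BH} constructed weak martingale solutions, and Breit, Feireisl, Hofmanov\'a and Maslowski \cite{BFHM} constructed stationary ones under the complete slip condition. Such solutions are not known to be unique. In one dimension, Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT} proved that an invariant measure exists when the pressure is linear. For one-dimensional stochastic Korteweg fluids, global well-posedness is due to Pescatore \cite{Pe}, and invariant measures are studied by Donatelli, Pescatore and Spirito \cite{DPS}. In several dimensions, for large data and large noise, the existence of global strong solutions and the uniqueness of the steady state have both, to our knowledge, remained open.

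The deterministic theory advanced recently. Huang, Meng and Zhang \cite{HMZ} proved that \eqref{NSK}--\eqref{coef} with $\eta=0$ has global strong solutions on the torus for large data, for $\gamma\ge1$ if $N=2$ and for $1\le\gamma<7/3$ if $N=3$. Their key idea is that the $L^p(\rho\,dx)$ norm of the effective velocity grows only like $\sqrt p$. Used at $p\approx\log\norm{\rho^{-1}}_{L^\infty}$, this bounds the supremum of the effective velocity by the square root of that logarithm. Later papers treat the whole space \cite{HGL}, other coefficients \cite{GHMZ}, the large-time behavior \cite{HuM} and bounded domains \cite{LLZ}. None of them considers a random force. Here we use the idea of \cite{HMZ} to settle the ergodic problem for \eqref{NSK}--\eqref{coef}.

We work in the box $\mathcal O=(0,\pi)^N$ with the complete slip conditions
\[
u\cdot\mathbf n=0,\qquad (\mathbb Du\,\mathbf n)_{\rm tan}=0,\qquad \partial_{\mathbf n}\rho=0\qquad\text{on }\partial\mathcal O,
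\]
imposed as usual by reflection. A function on $\mathbb T^N=(\mathbb R/2\pi\mathbb Z)^N$ is called \emph{symmetric} if it is even in each variable. A vector field is called symmetric if its $i$-th component is odd in $x_i$ and even in the other variables. The unknowns and the fields $f_k$ are symmetric. The lowest symmetric Fourier modes are the $N2^{N-1}$ fields
\begin{equation}\label{modes}
\Big(\sin x_i\prod_{j\in I}\cos x_j\Big)\be_i,\qquad 1\le i\le N,\quad I\subset\{1,\dots,N\}\setminus\{i\},
\end{equation}
where $\be_1,\dots,\be_N$ is the standard basis.

In terms of the effective velocity $v=u+\nabla\log\rho$ of \cite{Ju}, system \eqref{NSK} becomes
\begin{equation}\label{eff}
\begin{cases}
\rho_t+\divg(\rho v)=\Delta\rho,\\
dv=\big[\Delta v+(2\nabla\log\rho-v)\cdot\nabla v-\rho^{-1}\nabla P\big]dt+d\eta .
\end{cases}
\end{equation}
There is no It\^o correction, because $\rho$ is differentiable in time.

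We use the following notation. The symbol $\int f$ denotes the \emph{mean} of $f$ over $\mathcal O$, and
\[
\Pi f=f-\int f,\qquad \norm{f}_p=\norm f_{L^p},\qquad \norm f_{p,\rho}=\Big(\int\rho|f|^p\Big)^{1/p}.
\]
To build in the constraint $\int\rho=1$, we write $\rho=e^\phi/\int e^\phi$ with $\int\phi=0$. The phase space is the separable Banach space
\[
X=\Big\{U=(\phi,v)\in W^{1,4}(\mathbb T^N):\ \phi,v\text{ symmetric},\ \int\phi=0\Big\},
\]
with norm $\norm\cdot$. It contains all symmetric data with $0<\rho_0\in H^3$, $\int\rho_0=1$ and $u_0\in H^2$. Put $w=v-\eta$ and $\bar U=(\phi,w)$. Then \eqref{eff} is equivalent to $\bar U_t=\mathcal F(U):=\Delta U+\mathcal N(U)$, where
\[
\mathcal N(U)=\Big(\Pi\big(|\nabla\phi|^2-v\cdot\nabla\phi\big)-\divg v,\ \ (2\nabla\phi-v)\cdot\nabla v-P'(\rho)\nabla\phi\Big).
\]
Indeed, the first component gives the mass equation up to a term $c(t)\rho$, and $\int\rho=1$ forces $c=0$. For any continuous path $\omega$ with $\omega(0)=0$, a \emph{solution} on $[0,T]$ is a function $U\in C([0,T];X)$ such that
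\begin{equation}\label{mild}
\bar U(t)=e^{t\Delta}U_0+\int_0^te^{(t-s)\Delta}\big[\mathcal N(U(s))+(0,\Delta\eta(s))\big]ds .
\end{equation}
Let $\Omega$ be the space of such paths on $[0,1]$, with the supremum norm and the Wiener measure $\mathbb W$, and set
\[
M=M(\omega)=2+\sup_{0\le t\le1}|\omega(t)| .
\]
The constants $c,C>0$ and $q\ge1$ may change from line to line. They depend only on $N$, $\gamma$, $A$ and the $f_k$, unless stated otherwise, and never on $U_0$ or $\omega$. For $0<t\le1$ we write $\cM$ for any quantity of the form $(M/t)^q$. Since $M/t\ge2$, constants can be absorbed into $\cM$, and replacing $t$ by $t/4$ changes only $q$.

The first theorem constructs the dynamics. The second is our main result.

\begin{thm}\label{T1}
Let $N\in\{1,2,3\}$, and assume that
\begin{equation}\label{gam}
\gamma\in[1,\infty)\ \text{ if }N\le2,\qquad \gamma\in[1,3)\ \text{ if }N=3 .
\end{equation}
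For every $U_0\in X$ and every continuous path $\omega$ with $\omega(0)=0$ there is a unique global solution. It is smooth in $x$ for $t>0$. For each $k$ there is an exponent $q_k$, independent of $U_0$ and $\omega$, such that
\begin{equation}\label{univ}
\norm{\log\rho(t)}_{C^k}+\norm{u(t)}_{C^k}\le (M/t)^{q_k},\qquad 0<t\le1 .
\end{equation}
When $\omega$ is a Brownian motion, the solutions define a Feller Markov semigroup $\sP_t$ on $X$.
\end{thm}

\begin{thm}\label{T2}
Assume \eqref{gam}, and assume that the span of $f_1,\dots,f_d$ contains the fields \eqref{modes}. Then $\sP_t$ has a unique invariant probability measure $\mu$. There are $c,C,\delta>0$ such that, for all bounded Lipschitz $\Phi:X\to\mathbb R$ and all $t\ge0$,
\begin{equation}\label{mix}
\sup_{U_0\in X}\Big|\mathbb E\,\Phi(U(t))-\int_X\Phi\,d\mu\Big|\le Ce^{-ct^\delta}\big(\sup|\Phi|+\operatorname{Lip}\Phi\big).
\end{equation}
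For every $k$, the quantity $\norm{\log\rho}_{C^k}+\norm u_{C^k}$ has finite moments of all orders under $\mu$.
\end{thm}

\begin{rmk}
One Brownian motion suffices for $N=1$, four for $N=2$ and twelve for $N=3$, at all Reynolds and Mach numbers. In this sense Theorem \ref{T2} is a compressible counterpart of \cite{HM06} that also holds in three dimensions. By \eqref{mix} and the Markov property, the time average of $\Phi(U(t))$ over $[0,T]$ converges to $\int_X\Phi\,d\mu$ with mean square error $O(1/T)$.
\end{rmk}

\begin{rmk}
The bounds of \cite{HMZ} depend on the data, and their bound for $\rho^{-1}$ is raised to a power at each of many short time steps. For ergodicity we need bounds that forget the data, and we need the logarithm of the Lipschitz constant of the flow to be integrable in $\omega$. Estimate \eqref{univ} provides both. It does not give moments of the Lipschitz constant itself, which the method of \cite{HM06,HM11} requires. Bounds independent of the data are familiar for the Burgers equation \cite{Bo}, where they come from a maximum principle.
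\end{rmk}

\begin{rmk}
The relation \eqref{coef} and the flat walls are essential to the proof. We make no claim about the compressible Navier--Stokes equations without capillarity. We also do not know whether \eqref{mix} holds with $\delta=1$.
\end{rmk}

The proof has three steps. First, since $v_i$ vanishes on the walls $x_i=0,\pi$, its positive and negative parts can be weighted by different exponentials in $x_i$. This produces a superlinear damping. With exponential rate $\sqrt p$, it gives $\norm v_{p,\rho}\le\cM\sqrt p$ regardless of the data. Second, the idea of \cite{HMZ} turns this into a bound for $\norm v_\infty$ by, essentially, $\cM(\log\norm{\rho^{-1}}_\infty)^{1/2}$. A heat kernel argument bounds that logarithm \emph{linearly} in $\norm v_\infty$, so the two estimates close with polynomial constants. Third, the linearized system is approximately controllable through the noise. Two nearby solutions can therefore often be brought closer by a factor as small as we like, and this outweighs their separation at other times.

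Sections 2 and 3 contain the upper and lower bounds for the density. Section 4 gives the high-order estimates and proves Theorem \ref{T1}. Section 5 treats the linearized system, and Section 6 proves Theorem \ref{T2}.

\section{Upper bound for the density}

We assume \eqref{gam} from now on, and begin with the local theory.

\begin{lema}\label{local}
For $U_0\in X$ and $\omega\in\Omega$ there is a solution on $[0,T_0]$, where $T_0=(M+\norm{U_0})^{-q}$, and it satisfies $\norm U\le C(M+\norm{U_0})$ there. A solution on any interval $[0,T]$ is unique, and $\bar U\in C^1((0,T];C^k)$ for every $k$.
\end{lema}

\begin{proof}
Since $W^{1,4}\subset C^{0,1/4}$, we have $\phi\ge\max\phi-1$ on a ball of radius $c(1+\norm U)^{-4}$. Hence $\norm\rho_\infty\le C(1+\norm U)^{4N}$. The derivative of $\phi\mapsto\rho$ in the direction $\psi$ is $\rho(\psi-\int\rho\psi)$. Thus $\mathcal N:X\to L^2$ is smooth, preserves symmetry, and satisfies
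\begin{equation}\label{Nb}
\norm{\mathcal N(U)}_2+\norm{D\mathcal N(U)}_{X\to L^2}\le C(1+\norm U)^q .
\end{equation}
Also $\norm{e^{t\Delta}}_{L^2\to W^{1,4}}\le Ct^{-7/8}$ for $t\le1$. The contraction principle applied to \eqref{mild} gives existence and uniqueness. Away from $t=0$, heat kernel estimates place $U$ successively in $W^{1,5}$, $W^{1,8}$, $C^{1,1/8}$, $C^{2,1/8}$, and so on. Continuity in time follows by interpolation, and differentiability of $\bar U$ follows from the equation.
\end{proof}

Until the end of Proposition \ref{high}, we fix a solution on $[0,T]$ with $T\le1$, and $t$ denotes any time in $(0,T]$. We set
\[
R(t)=\sup_{[t,T]}\norm\rho_\infty,\qquad \Theta(t)=\sup_{[t,T]}\norm{\rho^{-1}}_\infty,\qquad K(t)=1+\sup_{[t,T]}\norm v_\infty .
\]
These functions are nonincreasing, at least $1$, and bounded on $(0,T]$. Two elementary facts will remove their dependence on the data.

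\begin{lema}\label{elem}
{\rm(i)} Let $\beta>0$. If $y\ge0$ is Lipschitz on $[s,t]$ and $y'+cy^{1+\beta}\le k(\tau)$ with $k\ge0$, then
\[
y(t)\le(c\beta(t-s))^{-1/\beta}+\int_s^tk\,d\tau .
\]
{\rm(ii)} Let $0<\vartheta<1$ be a constant. If $f\ge0$ is bounded on $(0,T]$ and $f(t)\le\cM f(t/4)^\vartheta$ for all $t$, then $f(t)\le\cM$.
\end{lema}

\begin{proof}
The right side in (i), as a function of $t$, is a supersolution that is infinite at $t=s$. In (ii), write $\cM=(M/t)^q$ and $m=q/(1-\vartheta)$. The finite number $Q=\sup_t(t/M)^mf(t)$ satisfies $Q\le4^{m\vartheta}Q^\vartheta$, so $Q\le C$.
\end{proof}

Define
\[
F_i=2\nabla\eta_i-A\rho^{\gamma-1}\be_i,\qquad b_i=-\Delta\eta_i-v\cdot\nabla\eta_i .
\]
Then $|F|\le C(M+\rho^{\gamma-1})$ and $|b|\le CM(M+|w|)$.

\begin{lema}\label{ident}
Let $g\in C^2(\mathbb R)$, with $g,g',g''$ evaluated at $w_i$, and let $n=\rho g$. Then
\begin{equation}\label{loc}
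n_t+\divg(nv)-\Delta n=\divg(\rho g'F_i)-\rho g''\,\nabla w_i\cdot(\nabla w_i+F_i)+\rho g'b_i .
\end{equation}
If $g(0)=g'(0)=0$, and $a=a(x_i)$ is any smooth function on $[0,\pi]$, then
\begin{equation}\label{wid}
\frac d{dt}\int a\rho g=\int\rho\Big[(a'v_i+a'')g-a'g'F_i\cdot\be_i-ag''\,\nabla w_i\cdot(\nabla w_i+F_i)+ag'b_i\Big].
\end{equation}
The total contribution of the pressure to \eqref{wid} is $-\int ag'\,\partial_iP$.
\end{lema}

\begin{proof}
Let $\mathcal L=\partial_t+(v-2\nabla\log\rho)\cdot\nabla-\Delta$. By \eqref{eff}, for any function $z$,
\[
(\rho z)_t+\divg(\rho zv)-\Delta(\rho z)=\rho\mathcal Lz,\qquad \rho\mathcal Lw_i=\divg(\rho F_i)+\rho b_i .
\]
The chain rule gives \eqref{loc}. Multiply it by $a$ and integrate over $\mathcal O$. On every face $v\cdot\mathbf n=0$. On the faces $x_i=0,\pi$ we have $w_i=0$, so $n$, $\nabla n$ and $g'$ vanish. On the faces $x_j=0,\pi$ with $j\ne i$ we have $\partial_ja=\partial_jn=F_i\cdot\be_j=0$. So no boundary term appears, and \eqref{wid} follows. Its pressure terms add up to $\int P\,\partial_i(ag')$, which we may integrate by parts for the same reason.
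\end{proof}

The weight $a$ is subject to no boundary condition, so the term $a'v_ig$ can be given a sign. Monotone weights are used in a similar way in the boundary stabilization of hyperbolic systems \cite{CAB}. We apply this first to the energy.

\begin{prop}\label{energy}
If $\gamma>1$, then
\[
\sup_{[t,T]}\int\rho^\gamma+\int_t^T\norm{\nabla\rho^{\gamma/2}}_2^2\,d\tau\le\cM .
\]
\end{prop}

\begin{proof}
Let
\[
E=1+\int\Big(\frac12\rho|w|^2+\frac{A}{\gamma-1}\rho^\gamma\Big),\qquad D=\int\big(\rho|\nabla w|^2+|\nabla\rho^{\gamma/2}|^2\big).
\]
The mass equation and \eqref{wid}, with $a=1$ and $g(s)=s^2/2$, give
\begin{equation}\label{enid}
E'+\int\rho|\nabla w|^2+\int\frac{P'(\rho)}{\rho}|\nabla\rho|^2=\int\big(\rho w\cdot b-2\rho\nabla\eta:\nabla w-P\divg\eta\big).
\end{equation}
Hence $E'+cD\le CM^2E$. Since $\int\rho=1$, the H\"older and Sobolev inequalities yield $\int\rho^{\gamma+1/2}\le C\norm{\rho^{\gamma/2}}_4^2\le CD+C\int\rho^\gamma$. By Young's inequality,
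\begin{equation}\label{gain}
\int\rho^{\gamma+1/2}\le C(1+D).
\end{equation}

Fix $\beta\in(0,1)$ with $(\gamma-\beta)/(1-\beta)\le\gamma+1/2$, and let $g(s)=s^3(1+s^2)^{\beta/2-1}$. Then
\[
|g|\le|s|^{1+\beta},\qquad sg\ge c|s|^{2+\beta}-C,\qquad |g'|\le C|s|^\beta,\qquad |g''|\le C .
\]
Put $I=\sum_i\int x_i\rho g(w_i)$, so that $|I|\le CE$. From \eqref{wid} with $a=x_i$,
\[
I'\ge c\int\rho|w|^{2+\beta}-CD-CM^2E-C\int|w|^\beta|\nabla P| .
\]
By Young's inequality and \eqref{gain},
\[
\int|w|^\beta|\nabla P|\le CD+C\int|w|^{2\beta}\rho^\gamma\le CD+C\int\Big(\rho|w|^2+\rho^{\frac{\gamma-\beta}{1-\beta}}\Big)\le C(D+E).
\]
For a small constant $\varepsilon$, the function $\mathcal V=E-\varepsilon I$ is therefore comparable to $E$, and
\[
\mathcal V'+cD+c\int\rho|w|^{2+\beta}\le CM^2\mathcal V .
\]
Let $\beta'=\min\{\beta/2,1/(2\gamma)\}$. Jensen's inequality and \eqref{gain} show that $1+D+\int\rho|w|^{2+\beta}\ge c\mathcal V^{1+\beta'}$. Consequently
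\[
\mathcal V'+cD+c\mathcal V^{1+\beta'}\le M^q .
\]
Lemma \ref{elem}(i) on $[t/2,t]$ gives $\mathcal V(t)\le\cM$. Integrating from $t$ onward finishes the proof.
\end{proof}

The next estimate has the $\sqrt p$ growth found in \cite[Lemma 3.1]{HMZ}, but it does not involve the initial data.

\begin{prop}\label{moments}
For all $p\ge6$ and $0<s<t\le T$, with $C$ independent of $p$,
\begin{equation}\label{mom}
\norm{w(t)}_{p,\rho}^2+\norm{v(t)}_{p,\rho}^2\le Cp\Big(\frac1{(t-s)^2}+M^3+\int_s^t\norm{\rho^{\gamma-1}}_{p,\rho}^2\,d\tau\Big).
\end{equation}
\end{prop}

\begin{proof}
For each $i$ we use \eqref{wid} twice, with $g=z^p$ and
\[
z=(w_i)_+,\quad a=e^{-\sqrt p\,x_i}\qquad\text{or}\qquad z=(-w_i)_+,\quad a=e^{-\sqrt p\,(\pi-x_i)} .
\]
In both cases $a'w_ig=-\sqrt p\,az^{p+1}$ and $a''=pa$. Moreover,
\[
-g''\nabla w_i\cdot(\nabla w_i+F_i)\le p^2z^{p-2}|F|^2,\qquad |a'g'F_i|\le a\big(pz^p+p^2z^{p-2}|F|^2\big).
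\]
Therefore
\begin{equation}\label{mom1}
\frac d{dt}\int a\rho z^p+\sqrt p\int a\rho z^{p+1}\le C\int a\rho\big(pMz^p+p^2z^{p-2}|F|^2+pz^{p-1}|b|\big).
\end{equation}
Let $Y^p$ be the sum of the $2N$ integrals $\int a\rho z^p$. Since $e^{-\pi}\le a^{1/p}\le1$, the quantities $Y$ and $\norm w_{p,\rho}$ are comparable, uniformly in $p$. The measures $a\rho\,dx$ have mass at most $1$, so the sum of the integrals $\int a\rho z^{p+1}$ is at least $cY^{p+1}$. We sum \eqref{mom1}, apply H\"older's inequality on the right, and divide by $\frac p2Y^{p-2}$. This gives
\[
(Y^2)'+\frac c{\sqrt p}Y^3\le CMY^2+CM^2Y+Cp\norm F_{p,\rho}^2 .
\]
The function $Y$ is locally Lipschitz, so the inequality also holds where $Y=0$. For $y=Y^2/p$, Young's inequality now yields
\[
y'+cy^{3/2}\le CM^3+C\norm{\rho^{\gamma-1}}_{p,\rho}^2 .
\]
We conclude by Lemma \ref{elem}(i) and the bound $|v-w|\le CM$.
\end{proof}

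\begin{prop}\label{upper}
We have $R(t)\le\cM$. Consequently, with $\cM$ independent of $p$,
\begin{equation}\label{sqrtp}
\sup_{[t,T]}\norm w_{p,\rho}\le\cM\sqrt p\qquad\text{for all }p\ge6 .
\end{equation}
\end{prop}

\begin{proof}
Write $R=R(t/4)$ and $m=(5\gamma-5-6\gamma/N)_+$. On $[t/4,T]$ we have $\rho^{6\gamma-5}\le1+R^m\rho^{\gamma+6\gamma/N}$. The Gagliardo--Nirenberg inequality gives
\[
\int\rho^{\gamma+6\gamma/N}\le C\norm{\rho^{\gamma/2}}_2^{12/N-4}\norm{\rho^{\gamma/2}}_{H^1}^6 .
\]
By Proposition \ref{energy},
\[
\int_{t/4}^T\norm{\rho^{\gamma-1}}_{6,\rho}^2\,d\tau=\int_{t/4}^T\Big(\int\rho^{6\gamma-5}\Big)^{1/3}d\tau\le\cM R^{m/3}.
\]
For $\gamma=1$ this bound is trivial, and so is the bound on $\norm\rho_\gamma$. Thus \eqref{mom} with $p=6$ and $s=t/4$ shows that
\[
\norm{\rho v}_6\le CR^{5/6}\norm v_{6,\rho}\le\cM R^{(5+m)/6}\qquad\text{on }[t/2,T].
\]
Let $\tau\in[t,T]$ and $0<h\le t/2$. Duhamel's formula for the mass equation on $[\tau-h,\tau]$ gives
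\[
\norm{\rho(\tau)}_\infty\le Ch^{-\frac N{2\gamma}}\norm{\rho(\tau-h)}_\gamma+C\int_0^hs^{-\frac12-\frac N{12}}\norm{(\rho v)(\tau-s)}_6\,ds .
\]
With $h=\frac t2R^{-\sigma}$ and $\sigma>0$ we obtain
\[
R(t)\le\cM\Big(R^{\frac{\sigma N}{2\gamma}}+R^{\frac{5+m}6-\frac{\sigma(6-N)}{12}}\Big).
\]
At $\sigma=2\gamma/N$ the second exponent is less than $5/6$ if $m=0$, and it equals $\gamma(1-2/N)$ if $m>0$. By \eqref{gam} it is less than $1$ in both cases. For $\sigma$ slightly below $2\gamma/N$, both exponents are less than $1$, and Lemma \ref{elem}(ii) gives $R(t)\le\cM$. Estimate \eqref{sqrtp} then follows from \eqref{mom} with $s=t/2$.
\end{proof}

\section{Positive lower bound for the density}

The first proposition is a version of \cite[Proposition 3.1]{HMZ} that is local in time. The decisive choice of $p$ is theirs. We replace their Moser iteration by one application of Duhamel's formula.

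\begin{prop}\label{logest}
We have
\begin{equation}\label{Klog}
K(t)\le\cM\sqrt{1+\log\Theta(t)+\log K(t/2)} .
\end{equation}
\end{prop}

\begin{proof}
Let $p\ge6$, $g(s)=(1+s^2)^{p/2}$ and $n=\rho g(w_i)$. Then $|g'|\le pg$ and $0\le g''\le p^2g$. On $[t/2,T]$ we have $|F|\le\cM$ and $|b|\le\cM K(t/2)$. So \eqref{loc} gives, on $\mathbb T^N\times[t/2,T]$,
\[
n_t-\Delta n\le\divg(n\Sigma)+\Lambda^2n,\qquad \Sigma=\frac{g'}gF_i-v,\qquad |\Sigma|\le\Lambda:=p\,\cM K(t/2).
\]
Fix $\tau\in[t,T]$. Let $h=c\Lambda^{-2}\le t/2$ and $Q=\sup_{0<\sigma\le h}\sigma^{N/2}\norm{n(\tau-h+\sigma)}_\infty$. Duhamel's formula on the second half of $[\tau-h,\tau-h+\sigma]$ and the positivity of the heat kernel yield
\[
Q\le C\sup_{[t/2,T]}\norm n_1+C(\Lambda h^{1/2}+\Lambda^2h)Q .
\]
For small $c$ the last term is absorbed. By \eqref{sqrtp}, $\norm{n(\tau)}_\infty\le C\Lambda^N(\cM\sqrt p)^p$, and hence
\[
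\norm{w_i(\tau)}_\infty\le\big(C\Theta(t)\Lambda^N\big)^{1/p}\cM\sqrt p .
\]
For $p=6+\log\Theta(t)+\log K(t/2)$ the first factor is at most $\cM$. This proves \eqref{Klog}.
\end{proof}

For an estimate in the opposite direction we use a kernel form of Hamilton's gradient estimate \cite{Ha}. Let $G_s(z)=(4\pi s)^{-N/2}e^{-|z|^2/4s}$. Convolutions are taken on $\mathbb R^N$.

\begin{lema}\label{kernel}
If $0<f\le R$, then at every point
\[
|\nabla G_s|*f\le Cs^{-1/2}(G_s*f)\sqrt{\log\frac{eR}{G_s*f}} .
\]
\end{lema}

\begin{proof}
Let $J=(G_s*f)(x)$ and $L=\log(eR/J)\ge1$. We have $|\nabla G_s(z)|=\frac{|z|}{2s}G_s(z)$. The region $|z|\le4\sqrt{sL}$ contributes at most $2\sqrt{L/s}\,J$. Its complement contributes at most
\[
Re^{-2L}\int_{\mathbb R^N}\frac{|z|}{2s}G_s(z)e^{|z|^2/8s}\,dz\le Cs^{-1/2}Re^{-2L}\le Cs^{-1/2}J .\qedhere
\]
\end{proof}

\begin{prop}\label{lower}
We have $K(t)+\log\Theta(t)\le\cM$.
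\end{prop}

\begin{proof}
Fix $x$ and $\tau\in(t/2,T]$. For $0\le s\le\tau-t/2$ put
\[
J(s)=\big(G_s*\rho(\tau-s)\big)(x),\qquad L(s)=\log\frac{eR(t/2)}{J(s)},
\]
so that $J(0)=\rho(x,\tau)$. The mass equation gives $J'(s)=(G_s*\divg(\rho v)(\tau-s))(x)$. With $K=K(t/2)$, Lemma \ref{kernel} shows that
\begin{equation}\label{Jp}
|J'|\le CKs^{-1/2}J\sqrt L,\qquad\text{that is,}\qquad \big|(\sqrt L)'\big|\le CKs^{-1/2}.
\end{equation}
Since $\rho$ is periodic with mean $1$, we also have $J(s)\ge ce^{-C/s}$. Thus
\[
-\log\rho(x,\tau)\le L(0)\le2L(s)+CK^2s\le C\Big(\log R(t/2)+\frac1s+K^2s\Big).
\]
For $\tau\ge t$ we may take $s=t/(2K)$. By Proposition \ref{upper},
\begin{equation}\label{ThK}
\log\Theta(t)\le\cM K(t/2).
\end{equation}
Inserting this in \eqref{Klog}, we find $K(t)\le\cM K(t/2)^{1/2}\le\cM K(t/4)^{1/2}$. Lemma \ref{elem}(ii) bounds $K$, and then \eqref{ThK} bounds $\log\Theta$.
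\end{proof}

\section{High-order estimates}

The density may still be as small as $e^{-\cM}$. To keep all bounds polynomial, we estimate derivatives relative to the local value of $\rho$.

\begin{prop}\label{high}
For each $k$ we have $\norm{\log\rho(t)}_{C^k}+\norm{v(t)}_{C^k}\le\cM$, with an exponent depending on $k$.
\end{prop}

\begin{proof}
In \eqref{Jp} we now know that $K,L\le\cM$, so $|(\log J)'|\le\cM s^{-1/2}$. Hence there is $h_0=1/\cM\le t/2$ such that $J(s)\le2J(0)$ for $s\le h_0$. By Lemma \ref{kernel}, the pointwise bound
\begin{equation}\label{rel}
|\nabla G_s|*\rho(\tau-s)\le\cM s^{-1/2}\rho(\tau)
\end{equation}
holds whenever $0<s\le h_0$ and $t/2\le\tau-s<\tau\le T$.

Let $Z=(\rho,\rho w)$ and $\Gamma=1+\norm{\nabla\log\rho}_\infty+\norm{\nabla w}_\infty$. The mass equation and \eqref{loc} with $g(s)=s$ show that on $[t/2,T]$
\[
|Z|\le\cM\rho,\qquad |Z_t-\Delta Z|\le\cM\Gamma\rho .
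\]
Also $\Gamma\le1+\cM\norm{\rho^{-1}\nabla Z}_\infty$. We differentiate Duhamel's formula for $Z$ on $[\tau-s,\tau]$ and use \eqref{rel}. This gives
\[
\Gamma(\tau)\le\cM\Big(s^{-1/2}+s^{1/2}\sup_{[\tau-s,\tau]}\Gamma\Big).
\]
For $h\le h_0$ let $Q=\sup_{0<\sigma\le h}\sigma^{1/2}\Gamma(t-h+\sigma)$. Taking $\tau=t-h+\sigma$ and $s=\sigma/2$, we get $Q\le\cM(1+h^{1/2}Q)$. If $h$ is a sufficiently high power of $t/M$, the last term is absorbed. Therefore $\Gamma(t)\le\cM$.

Now $\bar U_t-\Delta\bar U=\mathcal N(U)+(0,\Delta\eta)$ is bounded by $\cM$ on $[t/2,t]$, so $\norm{U(t)}_{C^{1,1/2}}\le\cM$. Suppose that $\norm U_{C^{k,1/2}}\le\cM$ on $[t/2,t]$ for some $k\ge1$. Since $P'(\rho)=A\gamma e^{(\gamma-1)\log\rho}\le\cM$, the right side is bounded by $\cM$ in $C^{k-1,1/2}$. Duhamel's formula gives $\norm{U(t)}_{C^{k+1,1/2}}\le\cM$. The claim follows by induction, together with the bound $\norm{\log\rho(t)}_\infty\le\cM$ from Propositions \ref{upper} and \ref{lower}.
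\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The bound of Proposition \ref{high} does not depend on $T$. By Lemma \ref{local}, the solution extends to $[0,1]$, and it satisfies \eqref{univ}. A solution restarted at time $s$ is a solution for the path $\omega(s+\cdot)-\omega(s)$. Hence the solution is global. It depends continuously on $U_0$ and on the path up to the current time, as the proof of the next proposition shows. Since Brownian increments are independent and stationary, the Markov and Feller properties follow.
\end{proof}

Let $S(U_0,\omega)=U(1)$ be the time-one map.

\begin{prop}\label{map}
The map $S:X\times\Omega\to X$ is of class $C^1$, and
\begin{align}
\norm{S(U_0,\omega)}_{C^2}&\le M^q,\label{S1}\\
\norm{S(U_0,\omega)-S(U_0',\omega)}&\le\exp\big((M+\norm{U_0}+\norm{U_0'})^q\big)\norm{U_0-U_0'} .\label{S2}
\end{align}
At each point, the partial derivative $D_US$ is a norm limit of operators of finite rank.
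\end{prop}

\begin{proof}
Estimate \eqref{S1} is contained in Proposition \ref{high}. Using Lemma \ref{local} on $[0,T_0]$ and Proposition \ref{high} on $[T_0,1]$, we get $\sup_{[0,1]}\norm U\le(M+\norm{U_0})^q$. By \eqref{Nb}, the difference $V$ of two solutions with the same path satisfies
\[
\norm{V(t)}\le\norm{V(0)}+\Lambda\int_0^t(t-s)^{-7/8}\norm{V(s)}\,ds,\qquad\Lambda=(M+\norm{U_0}+\norm{U_0'})^q .
\]
In the norm $\sup_te^{-C\Lambda^8t}\norm{V(t)}$, the integral operator has norm at most $1/2$. This proves \eqref{S2}. The same bound shows that the linearization of \eqref{mild} in $\bar U$ is invertible on $C([0,1];X)$. By the implicit function theorem, the solution is a $C^1$ function of $(U_0,\omega)$ with values in that space.

The linearized equation is a heat equation with right side in $L^\infty(0,1;L^2)$. So $D_US$ is bounded from $X$ to $H^{15/8}$. Since $H^{7/4}\subset W^{1,4}$, the Fourier truncations of $D_US$ converge in operator norm.
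\end{proof}

By \eqref{S1}, for each $m$ there is a compact set $\mathcal K_m\subset X$ containing $S(U_0,\omega)$ whenever $U_0\in X$ and $M(\omega)\le m$.

\begin{prop}\label{irred}
For each $r>0$ there are an even integer $n_0\ge2$ and $p_0>0$ such that
\[
\sP_{n_0}\big(U_0,\{\norm U<r\}\big)\ge p_0\qquad\text{for all }U_0\in X .
\]
\end{prop}

\begin{proof}
First let $\omega=0$. For $t\ge1$, Theorem \ref{T1} on $[t-1,t]$ gives $\norm{U(t)}_{C^2}\le C$ and $c\le\rho\le C$. Let $H''=P'(\rho)/\rho$ and $H(1)=H'(1)=0$. As in \eqref{enid}, now including $\gamma=1$,
\[
\frac d{dt}\int\Big(\frac12\rho|v|^2+H(\rho)\Big)+\int\big(\rho|\nabla v|^2+H''(\rho)|\nabla\rho|^2\big)=0 .
\]
Both $v$ and $\rho-1$ have mean zero on $\mathbb T^N$. Poincar\'e's inequality gives their exponential decay in $L^2$, and interpolation gives $\norm{U(t)}\le Ce^{-ct}$ for $t\ge1$. Choose an odd $n$ with $Ce^{-cn}<r$.

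By continuity and compactness, there is a neighborhood of the zero path on $[0,n]$ whose elements send all of $\mathcal K_3$ into $\{\norm U<r\}$ at time $n$. This neighborhood has positive Wiener measure. One initial step reaches $\mathcal K_3$ with probability at least $\mathbb W(M\le3)>0$. Take $n_0=n+1$.
\end{proof}

\section{Controllability of the linearized system}

From now on the span of the $f_k$ contains the fields \eqref{modes}. Let $\mathcal H\subset\Omega$ be the Cameron--Martin space, with $\norm h_{\mathcal H}=\norm{h'}_{L^2(0,1)}$. Let $\Omega_0$ be the Borel set of paths such that, for every rational $s\in(1/2,1)$, the vectors
\begin{equation}\label{incr}
2^{n/2}\big(\omega(s+2^{1-n})-\omega(s+2^{-n})\big),\qquad n\in\mathbb N,\quad s+2^{1-n}\le1,
\end{equation}
are dense in $\mathbb R^d$. Under $\mathbb W$ they are independent standard Gaussian vectors, so $\mathbb W(\Omega_0)=1$.

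The next proof follows the scheme of Mattingly and Pardoux \cite{MP}: the roughness of the noise forces the nonlinearity to spread it to new modes. See also \cite{AS,KNS}. Here the density is not forced, and it is reached in a separate step.

\begin{prop}\label{dense}
For all $U_0\in X$ and $\omega\in\Omega_0$, the space $D_\omega S(U_0,\omega)\mathcal H$ is dense in $X$.
\end{prop}

\begin{proof}
Let $\mathcal J_{s,t}$ be the evolution operator of $V_t=D\mathcal F(U(t))V$. It is bounded and strongly continuous on $X$, and
\[
D_\omega S(U_0,\omega)h=\sum_k\int_0^1\mathcal J_{s,1}(0,f_k)\,h_k'(s)\,ds .
\]
Let $\lambda\in X^*$ annihilate all these vectors. By the Hahn--Banach theorem, it suffices to show that $\lambda=0$. Put $\psi_s=\lambda\circ\mathcal J_{s,1}$. Let $\mathcal E$ be the space of smooth symmetric fields $\xi$ with $\psi_s(0,\xi)=0$ for all $s\in[1/2,1]$. Each $f_k$ belongs to $\mathcal E$.

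\textbf{Step 1.} Let $B(f,\xi)=f\cdot\nabla\xi+\xi\cdot\nabla f$. We claim that $\xi\in\mathcal E$ implies $B(f_k,\xi)\in\mathcal E$ for all $k$.

Let $V\in X$ be smooth and $s\ge1/2$. Duhamel's formula for $\mathcal J_{s,t}V-V$ gives
\begin{equation}\label{back}
\psi_s(V)=\lambda(V)+\int_s^1\psi_\tau\big(D\mathcal F(U(\tau))V\big)\,d\tau .
\end{equation}
Thus $s\mapsto\psi_s(V)$ is Lipschitz on $[1/2,1]$, with constant at most a fixed multiple of $\norm V_{C^3}$. For $\xi\in\mathcal E$, differentiating \eqref{back} yields
\begin{equation}\label{zero}
\psi_s\big(D\mathcal F(U(s))(0,\xi)\big)=0,\qquad 1/2\le s\le1 .
\end{equation}
Here
\begin{equation}\label{DF}
D\mathcal F(U)(0,\xi)=\Big(-\Pi\big(\rho^{-1}\divg(\rho\xi)\big),\ \ \Delta\xi+2\nabla\phi\cdot\nabla\xi-B(v,\xi)\Big).
\end{equation}
Since $v=w+\sum_k\omega_kf_k$, identity \eqref{zero} says that
\[
\alpha(s)\cdot\omega(s)=\psi_s\big(D\mathcal F(\bar U(s))(0,\xi)\big),\qquad\text{where }\alpha_k(s)=\psi_s(0,B(f_k,\xi)).
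\]
The function $\alpha$ is Lipschitz. So is the right side, because $\bar U\in C^1([1/2,1];C^j)$ for all $j$. It follows that $\alpha(s)\cdot(\omega(s')-\omega(s))=O(|s'-s|)$. For rational $s$, the scalar products of $\alpha(s)$ with the vectors \eqref{incr} therefore tend to zero. These vectors are dense, so $\alpha(s)=0$. By continuity $\alpha\equiv0$, which proves the claim.

\textbf{Step 2.} For a multi-index $m$, let $\xi_{i,m}=\big(\sin x_i\prod_j\cos^{m_j}x_j\big)\be_i$. A direct computation gives
\begin{equation}\label{sat}
B(\xi_{j,0},\xi_{i,m})=(m_j+2\delta_{ij})\,\xi_{i,m+\be_j}-m_j\,\xi_{i,m-\be_j},
\end{equation}
where the last term is absent if $m_j=0$. We show by induction on $|m|$ that $\xi_{i,m}\in\mathcal E$. If $m_i=0$ and all $m_j\le1$, this field is one of \eqref{modes}. Otherwise choose $j=i$ if $m_i\ge1$, and choose $j$ with $m_j\ge2$ if $m_i=0$. Apply \eqref{sat} with $m-\be_j$ in place of $m$. The coefficient of $\xi_{i,m}$ is $m_j-1+2\delta_{ij}>0$. The other two terms lie in $\mathcal E$, by the induction hypothesis and Step 1.

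The fields $\xi_{i,m}$ span all symmetric trigonometric polynomial fields. By density, $\psi_s(0,\xi)=0$ for every symmetric $\xi\in W^{1,4}$ and every $s\in[1/2,1]$.

\textbf{Step 3.} By Step 2, \eqref{zero} holds for all smooth symmetric $\xi$, and the second component of \eqref{DF} does not contribute to it. At $s=1$ we obtain
\[
\lambda\big(\Pi(\rho^{-1}\divg(\rho\xi)),0\big)=0,\qquad\rho=\rho(1).
\]
Let $g$ be smooth and symmetric with $\int g=0$. The equation $\divg(\rho\nabla\chi)=\rho\big(g-\int\rho g\big)$ has a unique smooth solution of mean zero on $\mathbb T^N$, and this solution is symmetric. Taking $\xi=\nabla\chi$ gives $\lambda(g,0)=0$. Together with Step 2, this shows that $\lambda=0$.
\end{proof}

We now perturb the noise so as to cancel most of the difference between two nearby solutions. This device is taken from Shirikyan \cite{Sh} and from \cite{KNS}. By choosing at random among finitely many fixed shifts, we need only the following consequence of the Cameron--Martin formula and Pinsker's inequality:
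\begin{equation}\label{CM}
\Big|\int_\Omega\big(g(\omega+h)-g(\omega)\big)\,d\mathbb W\Big|\le\norm h_{\mathcal H}\qquad\text{for Borel }g:\Omega\to[0,1].
\end{equation}

\begin{prop}\label{squeeze}
Let $\mathcal K\subset X$ be compact and $0<\varepsilon<1$. There are $r\in(0,1)$ and $C_*$, depending on $\mathcal K$ and $\varepsilon$, with the following property. For $U\in\mathcal K$ and $\norm{U'-U}\le r$ there are random paths $\omega,\tilde\omega$ and an event $\mathcal G$, with joint law depending measurably on $(U,U')$, such that:
\begin{enumerate}
\item[\rm(a)] $\omega$ has law $\mathbb W$, and the law of $\tilde\omega$ is within $C_*\norm{U-U'}$ of $\mathbb W$ in total variation;
\item[\rm(b)] $\mathbb P(\mathcal G)\ge1/2$, and $\norm{S(U,\omega)-S(U',\tilde\omega)}\le\varepsilon\norm{U-U'}$ on $\mathcal G$;
\item[\rm(c)] $\tilde\omega=\omega$ outside $\mathcal G$.
\end{enumerate}
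\end{prop}

\begin{proof}
Choose a compact set $\Omega_1\subset\Omega_0$ with $\mathbb W(\Omega_1)\ge1/2$. At a point of $\mathcal K\times\Omega_1$, approximate $D_US$ by an operator $\sum_l\lambda_l(\cdot)V_l$ of finite rank, using Proposition \ref{map}. Then approximate each $V_l$ by $-D_\omega S\,h_l$ with $h_l\in\mathcal H$, using Proposition \ref{dense}. This produces a bounded operator $\mathcal R=\sum_l\lambda_l(\cdot)h_l$ from $X$ to $\mathcal H$ with
\begin{equation}\label{eps}
\norm{D_US+D_\omega S\,\mathcal R}_{X\to X}<\varepsilon .
\end{equation}
Since $S$ is $C^1$, the same $\mathcal R$ works near that point. So we can cover $\mathcal K\times\Omega_1$ by open balls $O_1,\dots,O_n$ in $X\times\Omega$, such that \eqref{eps} holds with an operator $\mathcal R_j$ on the double of $O_j$.

Choose Lipschitz functions $\chi_j\ge0$ that vanish outside $O_j$, whose sum is at most $1$ everywhere and equals $1$ on $\mathcal K\times\Omega_1$. Put $\chi_0=1-\sum_{j\ge1}\chi_j$, $h_0=0$, and $h_j=\mathcal R_j(U'-U)$ for $j\ge1$. Draw $\omega$ with law $\mathbb W$, and then draw an index $j$ with probability $\chi_j(U,\omega)$. Set $\tilde\omega=\omega+h_j$ and $\mathcal G=\{j\ge1\}$.

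Property (c) is clear, and $\mathbb P(\mathcal G)\ge\mathbb W(\Omega_1)$. If $r$ is small, then on $\mathcal G$ the segment from $(U,\omega)$ to $(U',\tilde\omega)$ lies in the double of $O_j$. Integrating \eqref{eps} along it proves (b). Finally, for a Borel set $E\subset\Omega$,
\[
\mathbb P(\tilde\omega\in E)=\sum_{j=0}^n\int_\Omega\chi_j(U,\omega)\mathbf 1_E(\omega+h_j)\,d\mathbb W .
\]
Replace $\chi_j(U,\omega)$ by $\chi_j(U,\omega+h_j)$, and then remove the shift by \eqref{CM}. Each operation costs $O(\norm{U-U'})$, uniformly in $E$, and the resulting sum is $\mathbb W(E)$. This proves (a).
\end{proof}

\section{Proof of Theorem \ref{T2}}

We construct a transport cost that the dynamics decreases, in the spirit of the weak Harris theorems \cite{HMS,Bu}. For a bounded continuous $\mathsf d:X\times X\to[0,\infty)$, let $\mathcal W(\mu_1,\mu_2)$ be the infimum of $\mathbb E\,\mathsf d(U,U')$ over all couplings of $\mu_1$ and $\mu_2$. We use the convexity of this cost \cite[Theorem 4.8]{Vi}: for every such coupling $(U,U')$,
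\begin{equation}\label{convex}
\mathcal W(\mu_1\sP_t,\mu_2\sP_t)\le\mathbb E\,\mathcal W\big(\sP_t(U,\cdot),\sP_t(U',\cdot)\big).
\end{equation}

\textbf{Step 1. A logarithmic measure of closeness.} With $q$ from \eqref{S2}, define
\[
\ell(U,U')=-\log\norm{U-U'}-(3\norm U)^q-(3\norm{U'})^q,\qquad \ell(U,U)=+\infty .
\]
Then $\norm{U-U'}\le e^{-\ell(U,U')}$. By \eqref{S1} and \eqref{S2}, there is $q'\ge1$ such that $\zeta(\omega)=M(\omega)^{q'}$ satisfies
\begin{equation}\label{l1}
\ell\big(S(U,\omega),S(U',\omega)\big)\ge\ell(U,U')-\zeta(\omega).
\end{equation}
On the event $\mathcal G$ of Proposition \ref{squeeze} we have $\norm{S(U',\tilde\omega)}\le\norm{S(U,\omega)}+1$. After enlarging $q'$, independently of $\varepsilon$ and $\mathcal K$, we therefore have on $\mathcal G$
\begin{equation}\label{l2}
\ell\big(S(U,\omega),S(U',\tilde\omega)\big)\ge\ell(U,U')+\log\frac1\varepsilon-\zeta(\omega).
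\end{equation}

Let $\delta=1/(2q')$. Choose $m$ with $\mathbb W(M\le m)\ge1/2$, and choose $\varepsilon$ with
\[
\frac14\log\frac1\varepsilon\ge2+2\,\mathbb E\zeta .
\]
Apply Proposition \ref{squeeze} with this $\varepsilon$ and $\mathcal K=\mathcal K_m$. For a constant $\ell_0\ge1$ to be fixed in Step 2, put
\[
\mathsf d(U,U')=\exp\big(-\max\{\ell(U,U'),\ell_0\}^\delta\big).
\]
This function is continuous, vanishes on the diagonal, and is at most $e^{-\ell_0^\delta}$. Moreover,
\begin{equation}\label{dom}
\min\{1,\norm{U-U'}\}\le e^{\ell_0^\delta}\,\mathsf d(U,U').
\end{equation}

\textbf{Step 2. Nearby points.} We claim that, if $\ell_0$ is large and $\ell_0\le\ell=\ell(U,U')<\infty$, then
\begin{equation}\label{near}
\mathcal W\big(\sP_2(U,\cdot),\sP_2(U',\cdot)\big)\le(1-\delta\ell^{\delta-1})\,\mathsf d(U,U').
\end{equation}
The constants in this step do not depend on $\ell_0$.

Drive both solutions by the same path $\omega^1$ during the first unit of time, reaching $U_1$ and $U_1'$. If $M(\omega^1)\le m$, then $U_1\in\mathcal K_m$, and \eqref{l1} gives $\norm{U_1-U_1'}\le Ce^{-\ell}\le r$. In that case use the paths $\omega^2,\tilde\omega^2$ of Proposition \ref{squeeze} during the second unit of time. Otherwise use a fresh common path $\omega^2=\tilde\omega^2$. Call the resulting states $U_2$ and $U_2'$.

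The paths $\omega^1,\omega^2$ are independent with law $\mathbb W$, so $U_2$ has law $\sP_2(U,\cdot)$. The law of $U_2'$ is within $Ce^{-\ell}$ of $\sP_2(U',\cdot)$ in total variation. We can correct it by changing $U_2'$ on an event of that probability. As $\mathsf d\le1$,
\begin{equation}\label{Wb}
\mathcal W\big(\sP_2(U,\cdot),\sP_2(U',\cdot)\big)\le\mathbb E\,\mathsf d(U_2,U_2')+Ce^{-\ell}.
\end{equation}

Let $\mathcal G'$ be the event that $M(\omega^1)\le m$ and $\mathcal G$ occurs. Then $\mathbb P(\mathcal G')\ge1/4$. By \eqref{l1} and \eqref{l2},
\[
\ell(U_2,U_2')\ge\ell+Y,\qquad Y=\mathbf 1_{\mathcal G'}\log\frac1\varepsilon-\zeta(\omega^1)-\zeta(\omega^2).
\]
We have $\mathbb EY\ge2$ by the choice of $\varepsilon$. Also $\mathbb Ee^{2|Y|^\delta}\le C$, because $M$ has Gaussian tails. If $|Y|\le\ell^{1/4}$, Taylor's formula and $\delta\le1/2$ give
\[
e^{\ell^\delta}\mathsf d(U_2,U_2')\le e^{\ell^\delta-(\ell+Y)^\delta}\le1-\delta\ell^{\delta-1}Y+C\ell^{2\delta-2}Y^2 .
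\]
In all cases $e^{\ell^\delta}\mathsf d(U_2,U_2')\le e^{|Y|^\delta}$, since $(\ell+Y)_+^\delta\ge\ell^\delta-|Y|^\delta$. The expectation of $e^{|Y|^\delta}+|Y|$ over the event $\{|Y|>\ell^{1/4}\}$ is at most $C\ell^{-2}$. Hence
\[
\mathbb E\,\mathsf d(U_2,U_2')\le e^{-\ell^\delta}\big(1-2\delta\ell^{\delta-1}+C\ell^{2\delta-2}\big).
\]
With \eqref{Wb}, this proves \eqref{near} for a large $\ell_0$, which we now fix.

If $\ell(U,U')<\ell_0$, then $\mathsf d(U,U')$ is the maximum of $\mathsf d$. So $\mathcal W(\sP_2(U,\cdot),\sP_2(U',\cdot))\le\mathsf d(U,U')$ for \emph{all} pairs. By \eqref{convex}, $\sP_2$ does not increase $\mathcal W$, and \eqref{near} remains true at every later even time.

\textbf{Step 3. Arbitrary points.} Choose $r_0$ so small that $\ell(U,U')\ge\ell_0+1$ whenever $\norm U,\norm{U'}<r_0$. Take $n_0,p_0$ from Proposition \ref{irred} for this radius. If $\ell(U,U')<\ell_0$, the independent coupling gives
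\[
\mathcal W\big(\sP_{n_0}(U,\cdot),\sP_{n_0}(U',\cdot)\big)\le(1-p_0^2)e^{-\ell_0^\delta}+p_0^2e^{-(\ell_0+1)^\delta}\le(1-c_0)\,\mathsf d(U,U')
\]
for some $c_0\in(0,\delta]$. Let $L\ge\ell_0$ and $\theta=c_0L^{\delta-1}$. Considering the cases $\ell<\ell_0$, $\ell_0\le\ell\le L$ and $\ell>L$, we find for all $U,U'$ that
\[
\mathcal W\big(\sP_{n_0}(U,\cdot),\sP_{n_0}(U',\cdot)\big)\le(1-\theta)\,\mathsf d(U,U')+\theta e^{-L^\delta}.
\]
For $n\ge\ell_0$, take $L=n$ and iterate $n$ times by means of \eqref{convex}. The result is
\[
\sup_{U,U'}\mathcal W\big(\sP_{nn_0}(U,\cdot),\sP_{nn_0}(U',\cdot)\big)\le e^{-c_0n^\delta}+e^{-n^\delta}.
\]
The oscillation of $\sP_t\Phi$ over $X$ is nonincreasing in $t$. By \eqref{dom}, for all $t\ge0$,
\begin{equation}\label{osc}
\sup_{U,U'}|\sP_t\Phi(U)-\sP_t\Phi(U')|\le Ce^{-ct^\delta}\big(\sup|\Phi|+\operatorname{Lip}\Phi\big).
\end{equation}

\textbf{Step 4. Conclusion.} Since $\sP_{t+s}\Phi(U_0)$ is an average of $\sP_t\Phi$, estimate \eqref{osc} shows that $\sP_t(U_0,\cdot)$ is Cauchy in the bounded Lipschitz metric. This metric is complete on the probability measures on $X$. Let $\mu$ be the limit. It is invariant by the Feller property. Integrating \eqref{osc} in $U'$ against any invariant measure proves \eqref{mix} for that measure, and hence uniqueness. Finally, $\mu=\mu\sP_1$, so the moment bounds follow from \eqref{univ} at $t=1$ and the Gaussian tails of $M$. \qed

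\end{document}
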